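\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,enumitem,url}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{examples}[thm]{Examples}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Rae}{\R_{\mathrm{an},\exp}}
\newcommand{\RDe}{\R_{\mathcal{D},\exp}}
\newcommand{\Rse}{\R_{\mathrm{an}^*,\exp}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dcl}{dcl}

\begin{document}
\title{Volume functions of exponential o-minimal structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

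\begin{abstract}
We determine the volume functions of bounded-fibre families definable in $\Rae$ at generic points: they are exactly the functions of Denjoy's quasianalytic class $(k\log k)^k$. The o-minimal structure generated by this class and by $\exp$ is the smallest expansion of $\Rae$ which is locally stable under parametric integration. For the structure $\Rse$, generated by convergent generalized power series and $\exp$, we give a necessary and sufficient condition for a function to be a volume function on its whole domain. The sine function on $\R$ satisfies it.
\end{abstract}

\maketitle

\section{Introduction}

The volume of the fibres of a globally subanalytic family is a polynomial in globally subanalytic functions and their logarithms \cite{LR98,CLR}. Such polynomials form a class which is stable under parametric integration \cite{CM}. Cluckers, Comte, Rolin and Servi \cite{CCRS} enlarged it to stable classes containing real powers, complex powers and Mellin transforms of subanalytic functions. Families defined with real power functions were studied by Soufflet \cite{So} and Kaiser \cite{Ka}.

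Much less is known once the exponential is used to define the family. In 1997 van den Dries \cite{FOM} observed that no description of volumes was available for $\Rae$. He also asked whether the parametric integrals of an o-minimal structure are always definable in a larger o-minimal structure. The case of $\Rae$ is the problem which motivates \cite{CCRS}. These integrals need not be definable in $\Rae$ itself \cite{DMM2}, and the Pfaffian closure \cite{Sp} only provides antiderivatives without parameters. To our knowledge, the parametric integrals have not been described for any o-minimal structure which defines $\exp$.

We give such descriptions for families with bounded fibres. The answer is a regularity class rather than a list of generators: the quasianalytic class of Denjoy, whose $k$-th derivatives are bounded by $(Ck\log k)^k$. We prove that a volume function of $\Rae$ belongs to this class outside a definable set of lower dimension. Conversely, we prove that \emph{every} function of this class on a compact box, in any number of variables, is a volume function of $\Rae$.

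The first of these statements remains true if Denjoy functions are allowed in the definition of the family. Hence, locally, the process of adjoining integrals to $\Rae$ stops after one step. The result is the expansion by $\exp$ of one of the Denjoy--Carleman structures of Rolin, Speissegger and Wilkie \cite{RSW}, which is o-minimal. This solves the problem of \cite{FOM,CCRS} for $\Rae$ at generic points, and it identifies a structure which every global solution must contain. We do not decide whether a global solution exists.

For the larger structure $\Rse$ of van den Dries and Speissegger \cite{DS98,DS00} we obtain a global result: the volume functions are characterized by an estimate on derivatives in finitely many definable charts. In contrast with the subanalytic case, they obey no further constraint. The estimate allows oscillation, so van den Dries's general question has a negative answer for this classical structure.

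The factor $\log k$ can be seen on the integrand $e^{-y}/(1+\exp(-y^x))$, for $0<x<1$. Up to an error $e^{-N}$, only the range $y\le N$ matters. On that range, $\exp(-y^x)$ stays inside the unit disc for complex $x$ as long as $|\Im x|\log N<\pi/2$ and $y\geq1$.

Several ideas come from earlier work. We adjoin logarithms first and exponentials afterwards as in \cite{DMM}, and we use the logarithmic scales of \cite{LR97}. Producing quasianalytic functions from poles which approach the real axis goes back to Borel. A one-variable analogue of our converse theorem is \'Ecalle's description of cohesive functions as weak accelerates \cite{Ec}.

Section \ref{sec:main} states the results. Section \ref{sec:tools} collects facts from valuation theory and sets up a calculus of derivative estimates. In Section \ref{sec:prep} we prepare definable functions with respect to one variable, and in Section \ref{sec:int} we integrate them. Section \ref{sec:real} constructs families with prescribed volume.

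\section{Notation, definitions and main results}\label{sec:main}

``Definable'' means definable with real parameters. We put $\ell(t)=\log(e+t)$.

\subsection{Volume functions and Denjoy functions}

\begin{defn}
A \emph{volume function} of an o-minimal expansion of the real field is a function
\[
F(x)=\int_{\R^n}f(x,y)\dd y\qquad(x\in X\subseteq\R^m),
\]
where $X$ and $f$ are definable and, for each $x$, the function $f(x,\cdot)$ is bounded and has bounded support. Equivalently, $F(x)=\mathrm{vol}(A_x)-\mathrm{vol}(B_x)$ for two definable families of bounded sets.
\end{defn}

\begin{defn}
A $C^\infty$ function $F$ on an open subset of $\R^m$ is a \emph{Denjoy function} if on each compact subset there is $C$ such that
\[
|\partial^\alpha F|\le C^{1+|\alpha|}\,\alpha!\,\ell(|\alpha|)^{|\alpha|}\qquad(\alpha\in\mathbb N^m).
\]
Let $\R_{\mathcal D}$ be the expansion of the real field by the restrictions of Denjoy functions to compact boxes.
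\end{defn}

The sequence $\ell(k)^k$ is log-convex and $\sum1/(k\ell(k))=\infty$. So Denjoy functions are stable under composition and form a quasianalytic class, and $\R_{\mathcal D}$ is o-minimal and polynomially bounded \cite{RSW}. So is the expansion $\R_{\mathrm{an}^*}$ of the real field by the \emph{convergent generalized power series} \cite{DS98}. These are the absolutely convergent series $\sum c_\alpha x^\alpha$ whose support lies in a product of well-ordered subsets of $[0,\infty)$. Adding $\exp$ gives o-minimal expansions $\RDe$ and $\Rse$ of $\Rae$ \cite{DS00}.

\subsection{Volume functions at generic points}

\begin{thm}\label{thm:reg}
Let $F$ be a volume function of $\Rae$, $\RDe$ or $\Rse$ on an open set $X$. Then $F$ is a Denjoy function on a dense open subset of $X$ which is definable in the same structure.
\end{thm}

\begin{thm}\label{thm:real}
The restriction of any Denjoy function to a compact box is a volume function of $\Rae$.
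\end{thm}

Say that an o-minimal structure is \emph{locally stable under parametric integration} if each of its volume functions with open domain is definable near every point of a dense open subset of that domain.

\begin{cor}\label{cor:smallest}
The structure $\RDe$ is the smallest o-minimal expansion of $\Rae$ which is locally stable under parametric integration.
\end{cor}

\subsection{A global characterization}

\begin{thm}\label{thm:global}
Let $X$ be definable in $\Rse$ and let $F:X\to\R$ be any function. The following are equivalent.
\begin{enumerate}
\item $F$ is a volume function of $\Rse$.
\item $X$ is covered by the images of finitely many definable maps $\varphi:V\to X$, each defined on a bounded open set $V\subseteq\R^d$ with $d\ge0$, such that $F\circ\varphi$ is $C^\infty$ and
\begin{equation}\label{eq:global}
|\partial^\alpha(F\circ\varphi)(x)|\le\rho(x)\,\alpha!\,\bigl(C(\rho(x)+\ell(|\alpha|))\bigr)^{|\alpha|}\qquad(x\in V,\ \alpha\in\mathbb N^d)
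\end{equation}
for some constant $C$ and some continuous definable $\rho:V\to[1,\infty)$.
\end{enumerate}
\end{thm}

In \eqref{eq:global} the function $\rho$ may be unbounded, but the coefficient of $\ell(|\alpha|)$ is a constant.

\begin{examples}
(1) The series $\sum_{j\ge1}e^{-2^j/j}\cos(2^jx)$ is a Denjoy function which is nowhere analytic. By Theorem \ref{thm:real}, no structure with analytic cell decomposition defines all the volume functions of $\Rae$.

(2) Let $\varphi:(0,1)\to\R$ be a rational bijection. By Cauchy's inequalities, $\sin\circ\,\varphi$ satisfies \eqref{eq:global}. So there are two families of bounded sets, definable in $\Rse$, such that
\[
\mathrm{vol}(A_x)-\mathrm{vol}(B_x)=\sin x\qquad\text{for all }x\in\R.
\]
The same holds for every real entire function of finite order.
\end{examples}

\section{Toolbox}\label{sec:tools}

Until the end of Section \ref{sec:int}, $\cR$ is one of $\R_{\mathrm{an}}$, $\R_{\mathcal D}$, $\R_{\mathrm{an}^*}$. Its field of exponents $\Lambda$ is $\mathbb Q$, $\mathbb Q$, $\R$ respectively. Its \emph{primitives} are respectively the analytic germs at $0$, the Denjoy germs at $0$, and the convergent generalized power series. Unless stated otherwise, ``definable'' refers to $\cR_{\exp}=(\cR,\exp)$.

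\subsection{Model theory and valuations}

Fix an $|\R|^+$-saturated elementary extension $\mathbb M$ of $\cR_{\exp}$, with definable closure operator $\dcl$. A \emph{submodel} is an elementary substructure of the $\cR$-reduct of $\mathbb M$ containing $\R$. We write $L\langle z\rangle$ for the submodel generated by $L$ and $z$. An element is \emph{bounded} if its absolute value is less than a real number, and $\val$ is the valuation whose ring consists of the bounded elements. We write $a\lesssim b$ if $a/b$ is bounded, and $a\asymp b$ if $\val a=\val b$. We use the following known facts.

\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item Every $\cR$-definable function is piecewise given by terms in the restricted functions of $\cR$, division and roots (\cite{DMM} for $\R_{\mathrm{an}}$, \cite{RS} in general). Hence a subfield containing $\R$ is a submodel if it is stable under $\Lambda$-powers of positive elements and under evaluation of primitives at positive infinitesimals.
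\item $\cR_{\exp}$ is o-minimal and exponentially bounded. A submodel which is stable under $\exp$ and $\log$ is an elementary substructure of $\mathbb M$ \cite[Theorem B]{DS00}.
\item Let $O$ be a convex subring of a submodel $E$, with residue field $\res E$. Every maximal submodel contained in $O$ maps isomorphically onto $\res E$. If $L'\subseteq O$ is a submodel and the residue of $z'\in O$ is not in $\res L'$, then $L'\langle z'\rangle\subseteq O$ \cite{DL}.
\item (Wilkie inequality \cite{D97}.) If moreover $E=L\langle z\rangle$, then the rank of $\res E$ over $\res L$ and the $\Lambda$-dimension of the quotient of the value groups of $O$ and $O\cap L$ add up to at most $1$.
\item (Valuation property \cite[\S9]{DS00}.) If $\val L\langle z\rangle\ne\val L$, then $\val(z-\theta)\notin\val L$ for some $\theta\in L$.
\end{enumerate}

Call a definable map $\varphi$ on an open set $U$ \emph{definably analytic} if there is a definable $\rho:U\to[1,\infty)$ such that, for each $x\in U$, $\varphi$ extends holomorphically to the complex ball $B(x,1/\rho(x))$ and is bounded there by $\rho(x)$. Such maps are stable under composition.

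\begin{lem}\label{lem:generic}
A definable function on an open set is a Denjoy function on a dense open definable subset. If $\cR=\R_{\mathrm{an}^*}$, it is definably analytic on such a subset.
\end{lem}

\begin{proof}
By (F1), (F2) and compactness, the function is piecewise a composition of field operations, powers, $\exp$, $\log$, and primitives restricted to small open boxes $(0,\eta)^p$. Each of these has the stated property on its open domain. Take the interiors of the pieces.
\end{proof}

The next lemma is known as the residue property. We include the short proof.

\begin{lem}\label{lem:residue}
Let $O$ be a convex subring of $E=L\langle z\rangle$ such that $\res E\ne\res L$. Then for some $\theta,r\in L$ the element $(z-\theta)/r$ lies in $O$ and has residue outside $\res L$.
\end{lem}

\begin{proof}
Suppose not, and let $\mm$ be the maximal ideal of $O$. By (F4), $O$ and $O\cap L$ have the same value group. So for each $\theta\in L$ there is $\theta'\in L$ with $z-\theta'\in(z-\theta)\mm$. In particular $z-\theta\asymp\theta'-\theta$, and $\val E=\val L$ by (F5).

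Let $f(z)\in O$, where $f$ is $\cR$-definable over $L$. We can then find $c\in L$, $d\in L\cap O$ and $\theta_1<z<\theta_2$ in $L$ such that, on $(\theta_1,\theta_2)$, $f$ is $C^1$, $|f|\le d$ and $c\le|f'|\le2c$. Thus $c(\theta_2-\theta_1)\le2d$. Choose $\theta'\in L$ with $z-\theta'\in\min(z-\theta_1,\theta_2-z)\mm$. Then $f(z)-f(\theta')\in\mm$. Hence $\res E=\res L$, a contradiction.
\end{proof}

\subsection{Tame functions of one variable}

To express uniformity we use a nonstandard extension ${}^*\R$. Let $N\in{}^*\R$ be positive and infinite, and put
\[
\lambda=\log N,\qquad I={}^*[0,1],\qquad J=[0,1/\lambda],\qquad\mu(v)=\lambda+(v/N)^2.
\]
The letters $c,C$ denote positive \emph{standard} constants, which may change from line to line. A function is bounded if it is bounded by such a constant.

\begin{defn}
An internal function $v:I\to{}^*\R$ is \emph{tame} if:
\begin{enumerate}[label=(\alph*)]
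\item for each standard $j\ge1$, $v$ is $C^j$ and $|v^{(j)}|\le(2+|v|)^{C_j}$ on $I$, for some standard $C_j$;
\item for some $C$ and all $k\in{}^*\mathbb N$ with $1\le k\le N/C$, $v$ is $C^k$ on $J$ and
\[
|v^{(k)}|\le(1+|v|)\,k!\,(C\mu(v))^k\quad\text{on }J.
\]
\end{enumerate}
\end{defn}

All constants are tame. For $k\le N$ and each standard $\varepsilon>0$ we have
\begin{equation}\label{eq:key}
\mu(v)^k\le\lambda^k\bigl(1+|v|/(N\sqrt\lambda)\bigr)^{2k}\le\lambda^ke^{\varepsilon|v|}.
\end{equation}
Given a tame $v$ and $t\in J$, let $\tilde v(z)=\sum_{k\le N/C}v^{(k)}(t)z^k/k!$ be its Taylor polynomial. Writing $v$ for $v(t)$, we have
\begin{equation}\label{eq:taylor}
|\tilde v(z)-v|\le C(1+|v|)\mu(v)|z|\qquad\text{for complex }|z|\le c/\mu(v).
\end{equation}

We need an interpolation inequality of Cartan--Gorny type.

\begin{lem}\label{lem:interp}
Let $h$ be $C^n$ on an interval of length $d$, with $|h|\le A$ and $|h^{(n)}|\le Bn!\,d^{-n}$, where $0<A\le B$. Then $|h^{(k)}|\le C^nk!\,d^{-k}A^{1-k/n}B^{k/n}$ for $k<n$, with $C$ absolute.
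\end{lem}

\begin{proof}
The Taylor polynomial of order $n-1$ at a point $t$ is bounded by $2A$ on an interval of length $d'=d(A/B)^{1/n}$ containing $t$. Its $k$-th coefficient is therefore at most $C^nA/(d')^k$.
\end{proof}

\begin{lem}\label{lem:gain}
Let $v$ be tame, with $|v|,|v'|,|v''|\le A$ on $J$, where $1\le A\le N$. Then $|\tilde v(z)-v|\le CA|z|$ for $|z|\le c/\lambda$. In particular this holds with $A$ standard if $v$ is bounded.
\end{lem}

\begin{proof}
It suffices to show that $|v^{(k)}|\le Ak!\,C^k\lambda^{k-1}$ for $1\le k\le N/C$. This is given for $k\le2$. For $k>2$ apply Lemma \ref{lem:interp} to $h=v''$ on $J$, with $n=2(k-2)$ and $B=AC^n\lambda^2$.
\end{proof}

\begin{prop}\label{prop:rules}
The following rules hold, the inequalities being assumed on all of $I$.
\begin{enumerate}[label=\textup{(R\arabic*)},leftmargin=*]
\item Let $v_1,v_2$ be tame. Let $v=v_1+v_2$, or let $v=v_1v_2$ with $v_2$ bounded. If $|v_1|\le C(1+|v|)$, then $v$ is tame.
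\item If $v,w_1,\dots,w_p$ are tame, $v\ge-C$ and $|w_i|\le C(1+|v|)$, then $e^{-v}w_1\cdots w_p$ is bounded and tame.
\item Let $v\ge0$ be tame. Then $e^v$ is tame if $v\ge2\lambda$, or if $v/\lambda$ is bounded and tame, or if $v\le\log\lambda$.
\item Let $0<u\le1$ be tame. Then $1/u$ is tame if $u\ge1/\lambda$, or if $u\le N^{-2}$.
\item If $(b_1,\dots,b_p)$ has tame components and takes values in a standard compact box near which $G$ is a Denjoy function, then $G(b_1,\dots,b_p)$ is tame.
\item If $G$ is a convergent generalized power series and the $v_i$ are tame and larger than a suitable standard constant, then $G(e^{-v_1},\dots,e^{-v_p})$ is tame.
\item Let $w\ge1$ be tame and let $A,\delta>0$ be standard. If $|h|\le e^{-\delta w}$ and $he^{-Aw}$ is tame, then $h$ is tame.
\end{enumerate}
\end{prop}

\begin{proof}
The Leibniz and chain rules give (R1), as well as condition (a) in (R2)--(R5). To check (b) in (R2)--(R6), we fix $t\in J$, substitute Taylor polynomials and use Cauchy's inequalities.

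(R2) By \eqref{eq:taylor}, $|e^{-\tilde v}\tilde w_1\cdots\tilde w_p|\le Ce^{-|v|/4}$ for $|z|\le c/\mu(v)$. Conclude with \eqref{eq:key}.

(R3) We have $|\tilde v-v|\le1$ for $|z|\le c/((1+v)\mu(v))$. If $v\ge2\lambda$, this suffices, because $(1+v)\mu(v)\le Ce^v\le C\mu(e^v)$. In the other two cases Lemma \ref{lem:gain} applies with $A=C\lambda$, so $|\tilde v-v|\le C$ for $|z|\le c/\lambda$.

(R4) By Lemma \ref{lem:gain}, $|\tilde u-u|\le u/2$ for $|z|\le c/(\lambda+1/u)$. In both cases $\lambda+1/u\le2\mu(1/u)$.

(R5) For $k\le N$ we have $\ell(k)\le2\lambda$. So the Taylor polynomial of order $k$ of $G$, at any point of the box, is bounded on a complex ball of radius $c/\lambda$. By Lemma \ref{lem:gain}, $(\tilde b_1,\dots,\tilde b_p)$ stays in that ball for $|z|\le c'/\lambda$.

(R6) Write $G=\sum c_\alpha x^\alpha$. The positive exponents which occur have a minimum $\beta_0>0$. Let $v\ge1$ be tame and $\beta\ge\beta_0$. Then $|e^{-\beta\tilde v}|\le e^{-\beta v/2}$ for $|z|\le c/\mu(v)$. By \eqref{eq:key}, $|(e^{-\beta v})^{(k)}|\le e^{-\beta v/4}k!(C\lambda)^k$ on $J$. The chain rule gives $|(e^{-\beta v})^{(j)}|\le C_je^{-\beta v/4}$ on $I$ for standard $j$. These constants do not depend on $\beta$. Apply the Leibniz rule to each monomial and sum, using that $\sum|c_\alpha|e^{-\alpha\cdot v/4}$ is bounded.

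(R7) For (a), fix $t\in I$ and put $w_0=w(t)$. On a subinterval of length $(2+w_0)^{-C}$ containing $t$ we have $|w-w_0|\le1$. There $|h|\le Ce^{-\delta w_0}$ and, for standard $n$, $|h^{(n)}|\le C_ne^{(A+1)w_0}$. Lemma \ref{lem:interp} with $n=pj$, for a large standard $p$, bounds $h^{(j)}(t)$ by a standard constant independent of $t$.

For (b), let $t\in J$. On a subinterval of $J$ of length $d=c/\mu(w_0)$ containing $t$ we have $w_0/2\le w\le2w_0$. There $|h|\le e^{-\delta w_0/2}$. Also $|h^{(n)}|\le Ce^{4Aw_0}n!\,d^{-n}$ for $n\le N/C$, by \eqref{eq:taylor} applied to $w$ and to $he^{-Aw}$. Lemma \ref{lem:interp} with $n=pk$ gives $|h^{(k)}(t)|\le e^{-\delta w_0/4}k!(C\mu(w_0))^k$. Conclude with \eqref{eq:key}.
\end{proof}

\section{Preparation of definable functions}\label{sec:prep}

A sum of two tame functions need not be tame, because of cancellation. In this section we show that, near a given type, all cancellations can be accounted for by finitely many functions of the parameters and one function of the last variable.

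\subsection{Controlled elements}

We consider definable sets $Y$ with one distinguished coordinate, called $N$. A \emph{path} in $Y$ is an internal map $\gamma:I\to{}^*Y$ along which $N$ is constant, positive and infinite. Tameness along $\gamma$ refers to this value of $N$.

\begin{defn}
Let $p$ be a tuple in $\mathbb M$ whose coordinate $N$ is positive and infinite, and let $S\subseteq\dcl(p)$. An element $h\in\dcl(p)$ is \emph{controlled by $S$} if there are a definable set $Y$ containing $p$ and definable functions $f,g_1,\dots,g_q$ on $Y$ such that:
\begin{itemize}
\item $f(p)=h$ and all $g_i(p)$ belong to $S$;
\item $f$ is tame along every path in $Y$ along which all the $g_i$ are tame.
\end{itemize}
\end{defn}

We may shrink $Y$ to impose any definable condition which holds at $p$. Therefore control does not depend on the functions chosen to represent the elements, and it is transitive. For the same reason, rules (R1)--(R7) hold with ``controlled'' in place of ``tame'', the inequalities being assumed only at $p$.

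Fix $p$ and $S$. Let $\cV$ be a $\Lambda$-vector space of controlled elements which contains all bounded controlled elements. Call $h\in\dcl(p)$ \emph{split} if $h=0$ or $\log|h|\in\cV$. The nonzero split elements form a group, and $|h|^q$ is split if $h\neq0$ is split and $q\in\Lambda$. By (R2) and (R5):
\begin{equation}\label{eq:split}
\text{bounded split elements are controlled, and controlled elements $h\asymp1$ are split.}
\end{equation}

\begin{lem}\label{lem:ext}
Let $L\subseteq\dcl(p)$ be a submodel all of whose elements are split, and let $z\in\dcl(p)$. Assume one of the following:
\begin{enumerate}
\item $z-\theta$ is split for all $\theta\in L$;
\item $z\neq0$ is split and $\val z\notin\val L$.
\end{enumerate}
Then all elements of $E=L\langle z\rangle$ are split.
\end{lem}

\begin{proof}
Condition (2) implies (1): factor out the larger of $z$ and $\theta$, and use \eqref{eq:split} and (R1). So assume (1). We may suppose that $z\notin L$ and that $L$ is finitely generated over $\R$. By (F4), $E$ has finitely many convex subrings, and we argue by induction on their number. Let $O$ be the largest proper one, with maximal ideal $\mm$.

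We first find a submodel $E'$ of split elements with $O=E'+\mm$. Let $L'$ be a maximal submodel of $L\cap O$. If $\res E=\res L$, take $E'=L'$. Otherwise take $z'=(z-\theta)/r$ as in Lemma \ref{lem:residue}, and put $E'=L'\langle z'\rangle$. By (F3) and (F4), $E'$ lies in $O$ and maps isomorphically onto $\res E$, so it has fewer convex subrings than $E$. For $\theta'\in L'$ the element $z'-\theta'=(z-\theta-r\theta')/r$ is split. By induction, all elements of $E'$ are split.

Let $E_0$ be the set of split elements of $E$. By (F4) and (F5), $\val E=\val L+\Lambda\val(z-\theta)$ for some $\theta\in L$. So $E_0$ contains an element of each value in $\val E$.

We claim that $E_0$ is stable under addition. Let $h=h_1+h_2\ne0$ with $h_1,h_2\in E_0$. Dividing by an element of $E_0$, we may assume $h\asymp1$. Write $h=h'+\varepsilon$ with $h'\in E'$ and $\varepsilon\in\mm$. Choose $e^w\in E_0$ larger than $O$; then $w\in\cV$ is controlled. By maximality of $O$, there are $\delta>0$ and $A\in\mathbb N^{>0}$ with
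\[
|\varepsilon|\le e^{-\delta w},\qquad|h_1|,|h_2|\le e^{Aw}.
\]
Now $\varepsilon e^{-Aw}=(h_1+h_2-h')e^{-Aw}$ is a sum of three bounded split elements, so it is controlled. By (R7), $\varepsilon$ is controlled. So is $h'$, which is bounded and split. Hence $h$ is controlled, and it is split by \eqref{eq:split}.

Thus $E_0$ is a field. Let $g$ be the value of a primitive at positive infinitesimals of $E_0$. It is bounded, and controlled by (R5) or (R6). So $g+C$ is split for a large real $C$, and $g\in E_0$. By (F1), $E_0$ is a submodel. It contains $L$ and $z$, so $E_0=E$.
\end{proof}

\subsection{Logarithmic scales}

Let $p=(a,y)$, where $y$ is a single element not in $K=\dcl(a)$. Put $z_0=y$. If $z_i$ is defined and $\val(z_i-\theta_i)\notin\val K$ for some $\theta_i\in K$, put
\[
y_i=|z_i-\theta_i|,\qquad z_{i+1}=\log y_i.
\]
If there is no such $\theta_i$, we say that the scale \emph{stops at} $i$.

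Whenever $y_i$ is defined, $y_i\lesssim z_i-\theta$ for all $\theta\in K$. For $i\ge1$ and $\theta\in K$, the element $z_i-\theta$ is unbounded, since otherwise $y_{i-1}\asymp e^\theta\in K$. So for $i\ge1$ the element $y_i$ is infinite, and $z_j\lesssim\log y_i$ for $j>i$. Consequently, for finite sums with $q_j\in\Lambda$,
\begin{equation}\label{eq:dominant}
z_i-\theta+\sum_{j>i}q_jz_j\asymp z_i-\theta\qquad(i\ge1,\ \theta\in K).
\end{equation}
In particular, the $\val y_i$ are $\Lambda$-linearly independent over $\val K$. For $i\ge1$ consider the statement
\[
(P_i)\qquad z_i-\theta\text{ is controlled for every }\theta\in K.
\]
If $K\subseteq S$ and $y_i$ is controlled, then $(P_i)$ holds by (R1).

\begin{lem}\label{lem:all}
Assume that $K\subseteq S$, that $\lambda=\log N$ belongs to $K$ or equals $z_1$, and that $(P_i)$ holds for all $i\ge1$ for which $z_i$ is defined. If the scale stops at $n$, assume also that all bounded elements $(z_n-\theta)/r$ with $\theta,r\in K$ are controlled. Then every element of $\dcl(p)$ is controlled.
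\end{lem}

\begin{proof}
Let $\mathcal B$ be the space of bounded controlled elements. By \eqref{eq:dominant} and (R1), all elements of $\cV=K+\sum_{i\ge1}\Lambda z_i+\mathcal B$ are controlled. The elements of $K$ and the $y_i$ are split for $\cV$.

If the scale stops at $n$, adjoin $z_n$ to $K$ first. Each $z_n-\theta$ has the form $rb$ with $r\in K$ and $b\asymp1$ controlled, so Lemma \ref{lem:ext}(1) applies. By (F5) the value group does not change. In all cases, next adjoin the $y_i$ one at a time, using Lemma \ref{lem:ext}(2) and (F4). We obtain a submodel $L_1$ of split elements which contains $y$, $\lambda$ and all the $z_i$. Its value group is spanned by $\val K$ and the $\val y_i$. Since $\cR$ defines the restrictions of $\log$ to compact subintervals of $(0,\infty)$, $L_1$ is stable under $\log$.

By Zorn's lemma, choose a maximal submodel $L$ with $L_1\subseteq L\subseteq\dcl(p)$ such that $\log|h|$ lies in $L$ and is controlled for all $h\in L^\times$. Bounded elements of $L$ are controlled by (R2). An unbounded element is $\pm e^v$ with $v>0$ controlled. Either $v\ge2\lambda$, or $v/\lambda$ is a bounded element of $L$. So it is controlled by (R3). We may therefore now take $\cV=L+\mathcal B$.

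Suppose that $v\in L$ and $e^v\notin L$. Then $\val e^v\notin\val L$, because $L$ is stable under $\log$ and under the exponential of bounded elements. By Lemma \ref{lem:ext}(2), all elements of $L\langle e^v\rangle$ are split. This submodel has value group $\val L+\Lambda\val e^v$, so it is stable under $\log$. This contradicts maximality. Hence $L$ is stable under $\exp$, and $L=\dcl(p)$ by (F2).
\end{proof}

\begin{prop}\label{prop:N}
If $y=N$ is larger than every element of $K$, then $K$ controls every element of $\dcl(p)$.
\end{prop}

\begin{proof}
We can take all $\theta_i=0$. The $y_i$ are then the iterated logarithms of $N$, which are constant along paths. Apply Lemma \ref{lem:all}.
\end{proof}

\begin{prop}\label{prop:prep}
Assume that $N$ is a coordinate of $a$ and that $0<y<1$. For every finite $H\subseteq\dcl(p)$ there is a definable function $u(a,y)$ such that, at $p$:
\begin{enumerate}
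\item $0<u<1$, and $\partial y/\partial u:=(\partial u/\partial y)^{-1}$ exists and is bounded;
\item $K\cup\{u\}$ controls $\partial y/\partial u$ and all elements of $H$.
\end{enumerate}
\end{prop}

\begin{proof}
We will take for $u$ a function of some $z_n$, so that
\begin{equation}\label{eq:jac}
\partial y/\partial u=\pm\,y_0y_1\cdots y_{n-1}\,\partial z_n/\partial u.
\end{equation}
If $y_0$ is defined, it is infinitesimal, since $y$ is bounded. Then $y_0=e^{-|z_1|}$, and $y_i,z_i\lesssim z_1$ for $i\ge1$.

\emph{Case 1: the scale stops at $n$.} Let $S$ consist of $K$ and of all bounded elements $(z_n-\theta)/r$ with $\theta,r\in K$. If $n\ge1$, then $(P_n)$ holds by (R1). We prove $(P_i)$ for $1\le i<n$ by descending induction, by showing that $y_i=e^{z_{i+1}}$ is controlled. By (R3) it suffices to check that $z_{i+1}/\lambda$ is controlled when it is bounded. If $i+1=n$, it then belongs to $S$. Otherwise
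\[
z_{i+1}/\lambda=\theta_{i+1}/\lambda\pm\exp(z_{i+2}-\log\lambda),
\]
both terms are bounded, and we use $(P_{i+2})$ and (R2). By Lemma \ref{lem:all}, $S$ controls $\dcl(p)$.

If $n\ge1$, add $z_1,y_1,\dots,y_{n-1}$ to $H$. Then $H$ is controlled by $K$ and finitely many bounded elements $b_j=(z_n-\theta'_j)/r_j$. We may assume that one of the $r_j$ is $\asymp z_n$, and that $|r_1|$ is the least of the $|r_j|$. Put $u=\frac12+\varepsilon b_1$ for a small real $\varepsilon>0$. Each $b_j$ is an affine function of $u$ with bounded coefficients in $K$. So $K\cup\{u\}$ controls $H$. Moreover $\partial z_n/\partial u=r_1/\varepsilon$ lies in $K$ and is $\lesssim z_n$. If $n=0$ we are done. If $n\ge1$, apply (R2) to \eqref{eq:jac}.

\emph{Case 2: the scale does not stop.} Since $y_{i+1}\lesssim\log y_i$ for $i\geq1$, there is $n_0\ge1$ such that either $y_i\ge N^2$ for all $i\ge n_0$, or $y_i\le\lambda$ for all $i\ge n_0$. Let $n\ge n_0$ and $u_n=1/y_n$. By (R4), $K\cup\{u_n\}$ controls $y_n$. By (R1) it controls $z_n$. If $n>n_0$, it controls $y_{n-1}=e^{z_n}$, by the first or third case of (R3). Continuing in this way, it controls $y_i$ for $n_0\le i\le n$.

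Let $S=K\cup\{y_i:i\ge n_0\}$. Then $(P_i)$ holds for $i\ge n_0$, and for smaller $i$ by the induction of Case 1. By Lemma \ref{lem:all}, $S$ controls $\dcl(p)$. So for large $n$, the set $K\cup\{u_n\}$ controls $H$, $z_1$ and $y_1,\dots,y_n$. Take $u=u_n$. Then $\partial z_n/\partial u=\pm y_n^2$, and we apply (R2) to \eqref{eq:jac}.
\end{proof}

\section{Regularity of volume functions}\label{sec:int}

\subsection{Integration of controlled functions}

Let $Z$ be a definable set with a distinguished coordinate $N$. A bounded Borel function $\Phi$ on $Z$ is \emph{controlled} if there are a finite definable partition of $Z$ and finitely many definable functions $g_i$ with the following property: $\Phi$ is tame along every path which lies in one piece and along which all the $g_i$ are tame. Bounded definable functions are trivially controlled.

\begin{lem}\label{lem:int}
If $\Phi$ is controlled on $Z\times(0,1)$, then $\int_0^1\Phi(a,y)\dd y$ is controlled on $Z$.
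\end{lem}

\begin{proof}
Let $p=(a,y)$ be a point of $Z\times(0,1)$ in $\mathbb M$ with $N$ positive and infinite. If $y\in\dcl(a)$, then $p$ lies on a definable graph. Otherwise we apply Proposition \ref{prop:prep} to the $g_i(p)$. By saturation, finitely many of the resulting definable sets cover the part $\{N\ge N_1\}$ of $Z\times(0,1)$, for some real $N_1$. The remaining part contains no path.

By cell decomposition it suffices to integrate over one cell
\[
Y=\{(a,y):a\in A,\ y_-(a)<y<y_+(a)\}
\]
contained in one piece of the partition, and carrying a definable function $u:Y\to(0,1)$ with the following properties. It is $C^1$ and strictly monotone in $y$, and $\partial y/\partial u$ is bounded. The functions $g_i$ and $\partial y/\partial u$ are tame along any path in $Y$ along which $u$ and finitely many given definable functions of $a$ are tame. Add to these functions of $a$ the endpoints $u_-(a)<u_+(a)$ of the image of $u(a,\cdot)$.

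For $0<s<1$ define $y_s(a)$ by $u(a,y_s(a))=(1-s)u_-(a)+su_+(a)$. Then
\[
\int_{y_-(a)}^{y_+(a)}\Phi(a,y)\dd y=\int_0^1(u_+(a)-u_-(a))\,\Bigl(\Phi\,\Bigl|\frac{\partial y}{\partial u}\Bigr|\Bigr)(a,y_s(a))\dd s.
\]
Let $\gamma$ be a path in $A$ along which all the listed functions of $a$ are tame. For every $s\in{}^*(0,1)$, the function $u$ is tame along $(\gamma,y_s\circ\gamma)$, by (R1). So the integrand on the right is bounded and tame along $\gamma$.

The constants in (a) and (b) can be taken independent of $s$. Indeed, for each condition, the set of constants which work for all $s$ is internal and contains every positive infinite number, so it contains a standard one. Differentiating under the integral sign completes the proof.
\end{proof}

After rescaling the variables of integration, every volume function can be written as $F=BF_0$, where $B$ is definable and
\[
F_0(x)=\int_{(0,1)^n}f_0(x,y)\dd y,\qquad f_0\text{ definable},\quad|f_0|\le1.
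\]

\begin{prop}\label{prop:base}
There is a finite definable partition of $X$ and, on each piece $A$, there are definable functions $N_0,g_1,\dots,g_q$ with the following property. Let $\gamma:I\to{}^*A$ be internal, and let $N\ge N_0\circ\gamma$ be positive and infinite. If all the $g_i\circ\gamma$ are tame, then $F_0\circ\gamma$ is tame.
\end{prop}

\begin{proof}
Add a dummy variable $N$. By $n$ applications of Lemma \ref{lem:int}, $F_0$ is controlled on $X\times\R$ by finitely many definable functions of $(x,N)$. For each point $x$ of $X$ in $\mathbb M$, apply Proposition \ref{prop:N} to these functions at a point $(x,N)$ with $N>\dcl(x)$. By o-minimality, a definable set containing this point contains a set $\{x'\in A,\ N'\ge N_0(x')\}$, with $A$ and $N_0$ definable and $x\in A$. By saturation, finitely many such sets $A$ cover $X$.
\end{proof}

\subsection{Proof of the estimates}

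We use two elementary remarks. A function which is smooth along the lines of $m$ independent directions in $\R^m$, with locally bounded derivatives of every order along them, is $C^\infty$. A polynomial of degree $k\geq1$ which is bounded by $1$ on a cube of side $1/2$ in $[-1,1]^m$ has coefficients at most $C^k$. So, to estimate the derivatives of a function at $x\in(0,1)^m$, it suffices to estimate them along the segments
\[
\gamma_{x,z}(t)=x+t(z-x),\qquad0\le t\le1,\quad z\in[\tfrac14,\tfrac34]^m.
\]
For a map $\varphi:(0,1)^m\to A$ and $h=F_0\circ\varphi\circ\gamma_{x,z}$, consider the assertion
\begin{equation}\label{eq:seg}
h\text{ is }C^k\text{ and }|h^{(k)}|\le k!\,(D\log N)^k\text{ on }[0,1/\log N],\quad\text{for }1\le k\le N/D.
\end{equation}
If $h$ is tame, then \eqref{eq:seg} holds for every positive infinite $D$.

\begin{proof}[Proof of Theorem \ref{thm:reg}]
By Lemma \ref{lem:generic}, $X$ has a dense open definable subset $U$, contained in the union of the interiors of the pieces $A$, on which $N_0$ is continuous and $B$ and the $g_i$ are Denjoy functions. Let $\varphi$ map $(0,1)^m$ affinely onto a cube with compact closure in $U\cap A$. For positive infinite $N$, the $g_i\circ\varphi$ are tame along every internal segment $\gamma_{x,z}$. By Proposition \ref{prop:base}, so is $F_0\circ\varphi$.

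Thus the statement ``there is $D>1$ such that \eqref{eq:seg} holds for all $x$, $z$ and $N\ge D$'' is true in ${}^*\R$. By transfer it is true in $\R$. Taking $N=Dk$ shows that $F_0\circ\varphi$ is a Denjoy function. Hence $F=BF_0$ is a Denjoy function on $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}, $(1)\Rightarrow(2)$]
We use induction on $\dim X$. By cell decomposition we may assume that $X$ is open in $(0,1)^m$, and it suffices to cover each piece $A$ of dimension $m$ up to a set of lower dimension. Refining the partition, we may assume that for each $i$ one of $g_i$ and $1/g_i$ is bounded by $1$ on $A$. Call it $b_i$.

We use the parametrization theorem of Yomdin--Gromov and Pila--Wilkie \cite{PW}. For each $r\in\mathbb N$ it gives a finite set $\mathcal P_r$ of definable $C^r$ maps $\varphi:(0,1)^m\to A$ whose images cover $A$, such that the derivatives of order at most $r$ of $\varphi$ and of the $b_i\circ\varphi$ are bounded by $1$.

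For each $\varphi\in\mathcal P_r$, Lemma \ref{lem:generic} gives a dense open definable $V\subseteq(0,1)^m$ on which $B\circ\varphi$ and the $g_i\circ\varphi$ are definably analytic. Shrinking $V$, choose a continuous definable $\rho:V\to[1,\infty)$ so large that, for $x\in V$ and all $z$:
\begin{itemize}
\item $N_0\circ\varphi\circ\gamma_{x,z}\le e^{\rho(x)}$ on $[0,1]$;
\item $|(g_i\circ\varphi\circ\gamma_{x,z})^{(k)}|\le k!\,\rho(x)^k$ on $[0,1/\rho(x)]$, for all $k\ge1$.
\end{itemize}
The first condition can be met because we may take $N_0$ continuous on $A$.

Now let $r\in{}^*\mathbb N$ be infinite. Let $\varphi\in\mathcal P_r$ and $x\in V$, and let $N\ge e^{\rho(x)}$ be infinite. Then $g_i\circ\varphi\circ\gamma_{x,z}$ satisfies (a), by the bounds on $b_i\circ\varphi$. It satisfies (b), since $\lambda\ge\rho(x)$. So $F_0\circ\varphi\circ\gamma_{x,z}$ is tame.

By transfer there are $r\in\mathbb N$ and a real $D>1$ such that \eqref{eq:seg} holds for all $\varphi\in\mathcal P_r$, $x\in V$, $z$ and $N\ge De^{\rho(x)}$. The choice $N=Dke^{\rho(x)}$ gives \eqref{eq:global} for $F_0\circ\varphi$. Multiplication by $B\circ\varphi$ only requires a larger $\rho$. Finally, $\varphi((0,1)^m\setminus V)$ has dimension less than $m$.
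\end{proof}

\section{Construction of families with prescribed volume}\label{sec:real}

For $\xi\in\R^m$ put $\omega(\xi)=1+|\xi|/\ell(|\xi|)$, an increasing function of $|\xi|$. We will superpose many integrals which share their definable data and differ only in the coefficients of a convergent series.

\begin{defn}
Let $(F_\xi)$ be a family of complex-valued functions on a definable set $X$. It has \emph{weight} $M(\xi)$ if it is a finite sum of families of the form
\[
\int_{(0,1)^n}W(x,y)\sum_{\alpha\in\mathcal E^q}g_{\xi,\alpha}(Z(x,y))\,t(x,y)^\alpha\dd y,\qquad\mathcal E=\{1-2^{-j}:j\ge0\},
\]
with the following properties.
\begin{itemize}
\item $W$, $Z$ and $t$ are definable in $\Rse$ and do not depend on $\xi$.
\item Each $W(x,\cdot)$ is bounded, $t$ takes values in $(0,1]^q$, and $Z$ takes values in a compact subset of an open set $\Omega\subseteq\C^p$.
\item The $g_{\xi,\alpha}$ are holomorphic on $\Omega$ and Borel in $\xi$, and $\sum_\alpha\sup_\Omega|g_{\xi,\alpha}|\le CM(\xi)$.
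\end{itemize}
We speak of \emph{analytic weight} if $q=0$ and $W,Z$ are definable in $\Rae$.
\end{defn}

The set $\mathcal E$ is bounded and well ordered. So the real and imaginary parts of each $F_\xi$ are volume functions of $\Rse$, and of $\Rae$ if the weight is analytic. The following properties are immediate, for both kinds of weight. Weights multiply under products, by Fubini's theorem. They are preserved by definable substitutions and by gluing along finite definable partitions. If $(F_\zeta)$ has weight $M$ and $(\nu_\xi)$ is a Borel family of measures, then $(\int F_\zeta\dd\nu_\xi(\zeta))$ has weight $\int M\dd|\nu_\xi|$, provided this is finite: one integrates the coefficients $g_{\zeta,\alpha}$.

\subsection{Oscillating exponentials}

As a restricted analytic function, $e^{\ii\xi\cdot x}$ has weight $e^{\varepsilon|\xi|}$. Integration gains a logarithm.

\begin{prop}\label{prop:exp}
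For every $\varepsilon>0$, the family $(e^{\ii\xi\cdot x})_{\xi\in\R^m}$ has analytic weight $e^{\varepsilon\omega(\xi)}$ on every compact box.
\end{prop}

\begin{proof}
It suffices to obtain the analytic weight $e^{C\omega(\xi)}$, for some $C$, on the interval $[0,1]$. The general case follows by taking products, cutting the box into cubes of small side $\eta$, and using $\omega(\eta\xi)\le2\eta\,\omega(\xi)+C_\eta$.

Let $\Delta\subseteq\C$ be the set of points at distance more than $1$ from $(-\infty,0]$. For $x\in[0,1]$, the functions
\[
\kappa_\pm(x,t_1,t_2)=\frac{1}{t_1^2t_2^2\,\bigl((x+2)\log t_2-\log t_1\mp5\pi\ii\bigr)}
\]
are holomorphic near $\overline\Delta{}^2$, bounded there by $|t_1t_2|^{-2}$, and definable in $\Rae$. For real $t_1,t_2\ge e^2$, Cauchy's formula gives
\[
\kappa_\pm(x,t_1,t_2)=\frac1{(2\pi\ii)^2}\int_{(\partial\Delta)^2}\frac{\kappa_\pm(x,w_1,w_2)}{(w_1-t_1)(w_2-t_2)}\dd w_1\dd w_2.
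\]
We rewrite each Cauchy kernel as
\[
\frac1{w-t}=\int_0^1e^{w\sigma}g_t(\sigma,e^w)\dd\sigma,\qquad g_t(\sigma,z)=\frac{e^{-t\sigma}}{ze^{-t}-1}.
\]
On $\partial\Delta$ we have $|\Im w|\le1$ and $\Re w\le1$. So $e^{w\sigma}$ and $e^w$ are definable in $\Rae$ and bounded by $e$. The function $g_t$ is holomorphic and bounded by $2e^{2t}$ for $|\sigma|<2$, $|z|<4$. Parametrize $\partial\Delta$ semialgebraically by $(0,1)$, with $|w'|\le C|w|^2$. We see that the family $\kappa_\pm(\cdot,t_1,t_2)$ has analytic weight $e^{2t_1+2t_2}$.

Now let $\tau\ge2$ and $\zeta=a\pm5\pi\ii/\tau$, with $-1\le a\le2$. With $t_1=e^{(a+2)\tau}$ and $t_2=e^\tau$ we have
\[
\frac1{x-\zeta}=\tau\,t_1^2t_2^2\,\kappa_\pm(x,t_1,t_2).
\]
So these functions of $x$ have analytic weight $\exp(Ce^{4\tau})$. The functions $1/(x-\zeta)$ with $\Re\zeta\in\{-1,2\}$ have analytic weight $1$.

Finally, write $e^{\ii\xi x}$ as a Cauchy integral over the boundary of the rectangle $-1\le\Re\zeta\le2$, $|\Im\zeta|\le5\pi/\tau$, where $\tau=2+\ell(|\xi|)/8$. On that boundary $|e^{\ii\xi\zeta}|\le e^{40\pi\omega(\xi)}$. Moreover $e^{4\tau}=e^8(e+|\xi|)^{1/2}\le C\omega(\xi)$. The result follows.
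\end{proof}

\subsection{Denjoy functions}

A quasianalytic function cannot be cut off, so we cannot simply take its Fourier transform. Instead we allow the amplitude to depend holomorphically on $x$. The proof combines Ehrenpreis cut-off functions with a Gaussian localization, as in the FBI transform.

\begin{lem}\label{lem:fourier}
Let $V\subseteq\R^m$ be bounded and open, $F\in C^\infty(V)$ and $\rho:V\to[2,\infty)$. Assume that for each $x\in V$ the real ball $B(x,1/\rho(x))$ lies in $V$, and that on this ball
\[
|\partial^\alpha F|\le\rho(x)\,\alpha!\,\bigl(C(\rho(x)+\ell(|\alpha|))\bigr)^{|\alpha|}\qquad\text{for all }\alpha.
\]
Let $\mathcal U$ be the set of $(z,r)\in\C^m\times\C$ such that $|\arg r|<\pi/8$ and, for some $x\in V$, $|r|>\rho(x)$ and $|z-x|<1/(20|r|)$. Then there is a continuous function $a(z,r,\xi)$ on $\mathcal U\times\R^m$, holomorphic in $(z,r)$, such that
\[
|a(z,r,\xi)|\le\exp\bigl(C2^{|r|}-c\,\omega(\xi)\bigr)
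\]
and
\[
F(x)=\int_{\R^m}a(x,r,\xi)e^{\ii\xi\cdot x}\dd\xi\qquad\text{for }x\in V\text{ and real }r>\rho(x).
\]
\end{lem}

\begin{proof}
For $j\ge1$ let $n_j=2^{j+m}$, and let $U_j$ be the union of the balls $B(x,1/(2\rho(x)))$ with $\rho(x)\le j$. By \cite[Theorem 1.4.2]{Ho} there is a smooth $\chi_j$, equal to $1$ on $U_j$ and supported within distance $1/(3j)$ of $U_j$, with $|\partial^\alpha\chi_j|\le(Cjn_j)^{|\alpha|}$ for $|\alpha|\le n_j$. We take $\chi_1=0$. Then $|\partial^\alpha(\chi_jF)|\le j(Cjn_j)^{|\alpha|}$ for $|\alpha|\le n_j$, so
\[
|\widehat{\chi_jF}(\xi)|\le Cj\min\bigl(1,(Cjn_j/|\xi|)^{n_j}\bigr).
\]
Let $E_j$ be obtained from $\chi_jF$ by discarding the frequencies $|\xi|>R_j:=C_1jn_j$. If $C_1$ is large, $|E_j-\chi_jF|\le e^{-n_j}$. Put $F_j=E_{j+1}-E_j$. Then $F=\sum F_j$ on $V$, $\widehat F_j$ is supported in $|\xi|\le R_{j+1}$, and
\[
\|\widehat F_j\|_{L^1}\le Cn_j^{2m+1},\qquad|F_j|\le2e^{-n_j}\ \text{on }U_j.
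\]
Writing $w^2=\sum w_i^2$ for $w\in\C^m$, define
\[
a_j(z,r,\xi)=(2\pi)^{-m}\int_{\R^m}F_j(x')\,e^{-n_jr^2(z-x')^2}e^{-\ii\xi\cdot x'}\dd x'.
\]
The Gaussian equals $1$ at $x'=z$. So Fourier inversion gives $\int a_j(x,r,\xi)e^{\ii\xi\cdot x}\dd\xi=F_j(x)$. It remains to bound $\sum_j|a_j|$. Let $(z,r)\in\mathcal U$, with $x$ as in the definition of $\mathcal U$.

The Gaussian has modulus at most $\exp(0.015\,n_j-\frac12n_j|r|^2|x-x'|^2)$. If $j\ge|r|$, the ball $B(x,1/(2|r|))$ lies in $U_j$. Integrating separately over this ball and its complement, we get
\begin{equation}\label{eq:a1}
|a_j|\le Ce^{-n_j/10}\qquad(j\ge|r|).
\end{equation}
The Fourier transform of the Gaussian at $\eta$ has modulus at most
\[
C\exp\Bigl(\frac{|\eta|}{20|r|}-\frac{|\eta|^2}{6n_j|r|^2}\Bigr)\le C\exp\Bigl(\frac{n_j}{100}-\frac{|\eta|^2}{12n_j|r|^2}\Bigr).
\]
Convolving with $\widehat F_j$, we get for all $j$
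\begin{equation}\label{eq:a2}
|a_j|\le Ce^{n_j},\qquad\text{and}\qquad|a_j|\le C\exp\Bigl(n_j-\frac{|\xi|^2}{48n_j|r|^2}\Bigr)\ \text{ if }|\xi|\ge2R_{j+1}.
\end{equation}

Put $s=\max(j,|r|)$ and fix a large $C_2$. If $|\xi|\ge C_2s2^s$, then $|\xi|/s\ge n_j$ and $s\le2\ell(|\xi|)$, so \eqref{eq:a2} gives
\[
|a_j|\le Ce^{n_j-3|\xi|/s}\le Ce^{-n_j-\omega(\xi)/2}.
\]
If $|\xi|\le C_2s2^s$, then $\omega(\xi)\le C2^s$. In that case \eqref{eq:a1} gives $|a_j|\le Ce^{-n_j/20-c\,\omega(\xi)}$ for $j\ge|r|$, and \eqref{eq:a2} gives $|a_j|\le\exp(C2^{|r|}-\omega(\xi))$ for $j<|r|$. Hence $a=\sum_ja_j$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Let $Q$ be the box, and let $V$ be a neighbourhood of $Q$ with compact closure in the domain of the Denjoy function $F$. Lemma \ref{lem:fourier} applies with $\rho(x)=2+\sup_V|F|+1/\mathrm{dist}(x,\partial V)$. Fix a real $r>\max_Q\rho$. The functions $a(\cdot,r,\xi)$ are holomorphic on a fixed neighbourhood of $Q$, so they have analytic weight $e^{-c\,\omega(\xi)}$. By Proposition \ref{prop:exp}, the family $a(x,r,\xi)e^{\ii\xi\cdot x}$ has analytic weight $e^{-c\,\omega(\xi)/2}$. This weight is integrable over $\R^m$, and integration in $\xi$ gives $F$.
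\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smallest}]
By Theorem \ref{thm:reg}, $\RDe$ is locally stable. Work now in any locally stable o-minimal expansion of $\Rae$. By Theorem \ref{thm:real}, every Denjoy function is locally definable on a dense open set. We must show that a Denjoy function $F$ is definable near \emph{every} point, say near $0$.

Let $F$ be defined on $B(0,3\varepsilon)$ and locally definable on the dense open subset $U$. Choose a dense sequence $(x_j,w_j)$ in $B(0,\varepsilon)\times(0,1)$, with distinct $w_j$, such that $x_j-x_i\in U$ for $i<j$. Then
\[
G(x,w)=\sum_j2^{-j}F(x-x_j)\prod_{i<j}(w-w_i)
\]
is a Denjoy function on $B(0,\varepsilon)\times(0,1)$. So it is definable near some $(x_j,w_j)$. We have $G(x,w_j)=\sum_{i\le j}c_iF(x-x_i)$ with $c_j\ne0$, and the terms with $i<j$ are definable near $x_j$. Hence $F$ is definable near $0$.
\end{proof}

\subsection{Holomorphic functions with definable bounds}

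From now on ``definable'' refers to $\Rse$. If $a_j$ decreases to $0$ and $\sum|c_j|<\infty$, then $\sum c_je^{a_jT}$ is definable for $T\ge0$, whereas $\sum c_je^{-a_jT}$ may oscillate. A Gaussian integral links the two signs:
\begin{equation}\label{eq:gauss}
\Psi(b):=\int_0^\infty e^{-2by-y^2}\dd y=\sqrt\pi\,e^{b^2}-\int_0^\infty e^{2by-y^2}\dd y.
\end{equation}

\begin{lem}\label{lem:kernel}
On $\{T\ge0\}$, the family $1/(T+\zeta)$, indexed by the $\zeta$ with $|\zeta|\ge1$ and $|\arg\zeta|\le\pi/8$, has weight $|\zeta|$.
\end{lem}

\begin{proof}
Let $E=e^{-a^2-y^2-2Tay}$ on $(0,\infty)^2$. By symmetry $\iint aE=\iint yE$. Integration in $a$ gives $\iint(a+Ty)E=\sqrt\pi/4$. Hence $\iint aE=\sqrt\pi/(4(1+T))$. By scaling and analytic continuation in $\zeta$,
\[
\frac1{T+\zeta}=\frac{4\zeta}{\sqrt\pi}\int_0^\infty a\,e^{-a^2\zeta^2}\,\Psi(aT)\dd a.
\]
We show that the last integral has weight $1$. Below, the substitution $y=y'/(1-y')$ makes each integrand bounded in $y'\in(0,1)$, for fixed $T$.

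On $a\ge1$ put $a=j+\sigma$, with $j\ge1$ and $0\le\sigma\le1$. This part of the integral equals
\[
\int_0^1\!\!\int_0^\infty e^{-2\sigma Ty-y^2}g_\zeta(\sigma,e^{-2Ty})\dd y\dd\sigma,\qquad g_\zeta(\sigma,z)=\sum_{j\ge1}(j+\sigma)e^{-(j+\sigma)^2\zeta^2}z^j.
\]
The $g_\zeta$ are uniformly bounded for $|z|<2$ and complex $\sigma$ within $1/10$ of $[0,1]$.

On $a\le1$ put $a=2^{-j}\sigma$, with $j\ge0$ and $\frac12\le\sigma\le1$. This part equals
\[
\int_{1/2}^1\sum_jc_j(\sigma)\,\Psi(2^{-j}\sigma T)\dd\sigma,\qquad c_j(\sigma)=4^{-j}\sigma\,e^{-4^{-j}\sigma^2\zeta^2}.
\]
We have $|c_j|\le2\cdot4^{-j}$ for complex $\sigma$ within $1/20$ of $[\frac12,1]$. By \eqref{eq:gauss}, the sum over $j$ equals
\[
\sqrt\pi\,e^{\sigma^2T^2}\sum_jc_j(\sigma)\bigl(e^{-\sigma^2T^2}\bigr)^{1-4^{-j}}-\int_0^\infty e^{2\sigma Ty-y^2}\sum_jc_j(\sigma)\bigl(e^{-2\sigma Ty}\bigr)^{1-2^{-j}}\dd y.
\]
Both series have their exponents in $\mathcal E$.
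\end{proof}

\begin{lem}\label{lem:param}
Let $Y$ be a definable set, carrying finitely many definable functions $f_i$. Then $Y$ is covered by the images of finitely many definably analytic maps $\varphi:\R^d\to Y$, with $d\le\dim Y$, such that all the $f_i\circ\varphi$ are definably analytic.
\end{lem}

\begin{proof}
Use induction on $d=\dim Y$. A cell is a graph over an open cell, so after enlarging the list of the $f_i$ we may assume that $Y$ is open in $\R^d$. By Lemma \ref{lem:generic} and induction, we may assume that $Y$ is an open cell $\{x'\in Y',\ g(x')<x_d<h(x')\}$ on which the $f_i$ are definably analytic. Apply the induction hypothesis to $Y'$ and to those of $g,h$ which are finite. Parametrize the fibres by $(g+e^th)/(1+e^t)$, or by $g+e^t$, $h-e^t$ or $t$ if $g$ or $h$ is infinite.
\end{proof}

\begin{prop}\label{prop:holo}
Let $Y\subseteq\R^p$ and $\rho:Y\to[1,\infty)$ be definable. Let $(A_\xi)$ be a Borel family of holomorphic functions on the union of the complex balls $B(y,1/\rho(y))$, $y\in Y$, with $|A_\xi|\le\rho(y)$ on $B(y,1/\rho(y))$. Then $(A_\xi)$ has weight $1$ on $Y$.
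\end{prop}

\begin{proof}
By Lemma \ref{lem:param} and definable choice, we may assume $Y=\R^d$. We may also assume that $\rho$ is locally bounded, replacing $\rho(y)$ by
\[
1+2\inf\{\rho(y'):|y-y'|<1/(2\rho(y'))\}.
\]
By exponential boundedness there is $j\geq1$ such that $\rho\le\exp_{j-1}(s)$ on the ball $|y|\le s$, for all large $s$. Here the subscript denotes iteration. For a large constant $R$ put
\[
\langle w\rangle=(R^2+w^2)^{1/2},\qquad\psi(w)=\frac{\log_j\langle w\rangle}{\langle w\rangle}\,w.
\]
The map $\psi$ sends $\R^d$ onto $\R^d$, and $\rho(\psi(w))\le\log\langle w\rangle$ for real $w$. On the tube $\{|\Im w_i|<4\}$ it is holomorphic, and
\[
|\psi(w)-\psi(\Re w)|\le C\,\frac{\log\langle\Re w\rangle}{\langle\Re w\rangle}<\frac1{\log\langle\Re w\rangle}.
\]
So $A_\xi\circ\psi$ is holomorphic on the tube and bounded by $\log\langle\Re w\rangle$. It suffices to show that this family has weight $1$ on each orthant, say on $\{w_i\ge0\}$.

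Substitute $w_i=\log(1+T_i/2)$. The function
\[
H_\xi(T)=A_\xi(\psi(w))\prod_i(T_i+2)^{-3}
\]
is holomorphic near the product of the closed sectors $|\arg(T_i+1)|\le7\pi/8$. It is bounded there by $C\prod_i(1+|T_i|)^{-5/2}$. Apply Cauchy's formula in each variable. The boundary of each sector consists of points $-\zeta$ with $|\zeta|\ge1$ and $|\arg\zeta|\le\pi/8$. So $H_\xi$ is a superposition of the functions $\prod_i(T_i+\zeta_i)^{-1}$, which have weight $\prod_i|\zeta_i|$ by Lemma \ref{lem:kernel}. Since $|\zeta|^{-3/2}$ is integrable along the boundary, $(H_\xi)$ has weight $1$. Multiplication by the definable factor $\prod_i(T_i+2)^3$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}, $(2)\Rightarrow(1)$]
By definable choice it suffices to show that each $F\circ\varphi$ is a volume function on $V$. With $\delta(x)=\frac12\mathrm{dist}(x,\partial V)$, replace $\rho(x)$ by the definable function
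\[
2+1/\delta(x)+\max_{|x'-x|\le\delta(x)}\rho(x').
\]
Then Lemma \ref{lem:fourier} applies to $F\circ\varphi$ and gives an amplitude $a$. The functions $e^{c\,\omega(\xi)}a(z,r,\xi)$ satisfy the hypothesis of Proposition \ref{prop:holo} on the definable set $\{(x,\rho(x)+1):x\in V\}$. So the family $a(x,\rho(x)+1,\xi)$ has weight $e^{-c\,\omega(\xi)}$ on $V$. As $V$ is bounded, Proposition \ref{prop:exp} shows that $a(x,\rho(x)+1,\xi)e^{\ii\xi\cdot x}$ has the integrable weight $e^{-c\,\omega(\xi)/2}$. Integration in $\xi$ gives $F\circ\varphi$.
\end{proof}

\end{document}
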